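# Finite clusters in slightly supercritical percolation: mean-field exponents and the scaling function

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the triangle condition implies mean-field behaviour of the finite clusters above the critical point: the truncated susceptibility has exponent $\gamma'=1$, and the supercritical gap exponent is $2$. On high-dimensional lattices we prove sharp bounds on the volume and radius of finite clusters, which give $\nu'=1/2$. We then extend the Hara–Slade asymptotic formula for the critical two-point function in a magnetic field to both sides of $p_c$. In particular, $\theta$ has a positive right derivative at $p_c$, and the mean finite-cluster sizes at $p_c+\varepsilon$ and $p_c-\varepsilon$ are asymptotically equal.

## 1. Introduction

Consider Bernoulli bond percolation on an infinite connected transitive graph with vertex set $V$ and finite degree $\Delta$. Let $K_x$ be the cluster of $x$, and let $K=K_o$ for a fixed root $o$. Put $\theta(p)=P_p(|K|=\infty)$, $\tau_p(x,y)=P_p(x\leftrightarrow y)$ and $\chi(p)=E_p|K|$. The truncated quantities are
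$$\tau^f_p(x,y)=P_p(x\leftrightarrow y,\ |K_x|<\infty),\qquad \chi^f(p)=E_p[|K|;|K|<\infty].$$
The *triangle condition* is
$$\nabla:=\sum_{x,y}\tau_{p_c}(o,x)\tau_{p_c}(x,y)\tau_{p_c}(y,o)<\infty.$$

On $\mathbb Z^d$, with nearest-neighbour or spread-out edges, write $|x|$ for the sup norm, $\langle x\rangle=\max(1,|x|)$ and $\operatorname{rad}K=\sup_{x\in K}|x|$. There the triangle condition follows from
$$d>6\quad\text{and}\quad \tau_{p_c}(0,x)\asymp\langle x\rangle^{2-d}.\tag{T}$$
Condition (T) holds for the nearest-neighbour model when $d\ge11$, and for sufficiently spread-out models when $d>6$ [HHS, Ha2, FH].

Define
$$M(p,h)=1-E_p[e^{-h|K|};|K|<\infty],\qquad \hat\tau_{p,h}(k)=E_p\Big[e^{-h|K|}\sum_{x\in K}e^{ik\cdot x};|K|<\infty\Big].$$
For the nearest-neighbour model with $d$ large, and for sufficiently spread-out models with $d>6$, Hara and Slade [HS] proved that there are $\mathsf A,\mathsf D>0$ such that, as $h,k\to0$,
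$$\hat\tau_{p_c,h}(k)\sim\frac{\mathsf A}{\mathsf D^2k^2+2^{3/2}\sqrt h},\qquad M(p_c,h)\sim\mathsf A\sqrt{h/2}.\tag{1.1}$$

### Previous results

For $p\le p_c$ the high-dimensional theory is well developed. The main exponents are known [AN, BA, Ha1, KN], as are sharp near-critical estimates [CHS, HMS]. The super-Brownian scaling limit at $p_c$ was recently established by Blanc-Renaudie and Hutchcroft [BH]; see also [CCHS2].

Much less is known for $p>p_c$.

- Barsky and Aizenman [BA] proved $\theta(p)\asymp p-p_c$ under the triangle condition.
- For each fixed $p>p_c$, finite clusters have rapidly decaying tails. See [G, Chapter 8] for $\mathbb Z^d$ and [DERST] for all transitive graphs. These results do not give the critical exponents.
- Hutchcroft [Hu3] determined the near-critical behaviour of finite clusters under the $L^2$ boundedness condition. That condition forces the graph to be nonamenable.
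- Gu, Hutchcroft and Li [GHL] recently found the exponents of the diffusivity, the time constant and slab thresholds in high dimensions. They point out that the sharp theory of large finite supercritical clusters remains open.

### Results

Constants depend only on the graph unless indicated. In Theorems 1 and 2, $p=p_c+\varepsilon$ with $\varepsilon>0$ sufficiently small.

**Theorem 1.** *On a unimodular transitive graph satisfying the triangle condition, for all $n\ge1$,*
$$c\,n^{-1/2}e^{-C\varepsilon^2n}\le P_p(n\le|K|<\infty)\le C\,n^{-1/2}e^{-c(\varepsilon^2n)^{1/15}}.$$
*Consequently $\chi^f(p)\asymp\varepsilon^{-1}$, and $E_p[|K|^j;|K|<\infty]\asymp_j\varepsilon^{1-2j}$ for every $j\ge1$.*

**Theorem 2.** *Assume* (T), *and put $\xi=\varepsilon^{-1/2}$.*

*(a) For $1\le n\le\xi^{d-2}$,*
$$c\,n^{-1/2}e^{-C\varepsilon^2n}\le P_p(n\le|K|<\infty)\le C\,n^{-1/2}e^{-c\varepsilon^2n}.$$

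*(b) For all $r\ge1$,*
$$c\,r^{-2}e^{-Cr/\xi}\le P_p(r\le\operatorname{rad}K<\infty)\le C\,r^{-2}e^{-cr/\xi}.$$

*(c) For all $x$, $\ \tau_p^f(0,x)\le C\langle x\rangle^{2-d}e^{-c|x|/\xi}$.*

Thus the supercritical correlation length has order $(p-p_c)^{-1/2}$. This holds whether it is defined by exponential decay or by spatial moments of $\tau^f_p$.

**Theorem 3.** *Assume* (T) *and* (1.1). *There is $\mathsf B>0$ with the following property. Fix $k\in\mathbb R^d$, $t\in\mathbb R$ and $s\ge0$ with $(t,s)\ne(0,0)$. Put $p=p_c+t\delta$ and $h=s\delta^2$. As $\delta\downarrow0$,*
$$\frac{M(p,h)}{\delta}\to\frac{\mathsf A}{\sqrt2}\Big(\mathsf Bt+\sqrt{s+\mathsf B^2t^2}\Big),\qquad \delta\,\hat\tau_{p,h}(\sqrt\delta\,k)\to\frac{\mathsf A}{\mathsf D^2k^2+2^{3/2}\sqrt{s+\mathsf B^2t^2}}.$$
*In particular,*
$$\theta(p_c+\varepsilon)\sim\sqrt2\,\mathsf{AB}\,\varepsilon,\qquad \chi^f(p_c+\varepsilon)\sim\chi(p_c-\varepsilon)\sim\frac{\mathsf A}{2^{3/2}\mathsf B\,\varepsilon}.$$

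The power $1/15$ is not optimised. Some restriction on $n$ in Theorem 2(a) is necessary, since for fixed $p$ the tail is eventually of surface order [G, Chapter 8]. We do not determine the sharp rate for $n\gg\xi^{d-2}$.

### Method

We count the edges at which a finite cluster of size $n$ touches an infinite cluster. A fluctuation argument shows that there are rarely many more than $\sqrt n$ of them. This idea comes from [AKN] and [Hu4, Proposition 2.4], and Lemma 3.2 is a weighted version of it.

The main new ingredient is a bound in the other direction, Lemma 3.1, obtained from the sharpness argument of Duminil-Copin and Tassion [DT]. It holds for every finite set. Under (T), it says that the expected number of such edges is at least a constant times $\varepsilon$ times the capacity of the set. Clusters typically have capacity of order $n$. So the two bounds conflict when $\varepsilon n\gg\sqrt n$, that is, when $n\gg\varepsilon^{-2}$.

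## 2. Preliminaries

We assume the hypotheses of Theorem 1 throughout. Until Section 7,
$$p=p_c+\varepsilon,\quad q=p_c-\varepsilon,\quad m=\varepsilon^{-2},\quad \ell=\lceil1/\varepsilon\rceil.$$
Write $\tau=\tau_{p_c}$ and $f(A)=\sum_{x\in A}f(x)$. Let $d_\omega$ be the graph distance in the open subgraph, with balls $B(x,r)$. A vertex $x$ *has an $r$-arm* if $d_\omega(x,y)=r$ for some $y$. A connection *off $A$* is an open path with no vertex in $A$. We use the Harris and BK inequalities and Russo's formula freely [G].

Let $T_{p'}$ be the matrix $(\tau_{p'}(x,y))$, and let $T=T_{p_c}$. For $p'<p_c$, $T_{p'}$ is positive semidefinite on $\ell^2(V)$, with norm at most $\chi(p')$. Letting $p'\uparrow p_c$ gives $T^3(x,y)\le\nabla$ for all $x,y$.

We use the following known results.

**(I1)** [AN, BA, Hu2] $\chi(q)\asymp\varepsilon^{-1}$ and $P_{p_c}(|K|\ge n)\asymp n^{-1/2}$.

**(I2)** [AN] $P_q(y,z\in K_x)\le\sum_w\tau_q(x,w)\tau_q(w,y)\tau_q(w,z)$, and $E_q|K|^j\le(2j-3)!!\,\chi(q)^{2j-1}$. With (I1), this gives
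$$E_q[|K|e^{c|K|/m}]\lesssim\varepsilon^{-1},\qquad P_q(|K|\ge n)\lesssim n^{-1/2}e^{-cn/m}.\tag{2.1}$$

**(I3)** [KN] For percolation with parameter $p_c$ on any subgraph, a given vertex has an $r$-arm with probability at most $C/r$. The proof uses only the volume bound in (I1), so it applies in our setting.

**Thinning.** For $p'<p''$, retaining each $p''$-open edge with probability $p'/p''$ gives $p'$-percolation. If an event persists whenever some $j$ witnessing open edges are retained, then its $P_{p''}$-probability is at most $(p''/p')^j$ times its $P_{p'}$-probability. This applies to $r$-arms, with a geodesic as witness.

Let $p'\le p_c+3\varepsilon$ and $r\le\ell$. By thinning, (I3) remains valid at $p'$. Thinning to $p_c(1-1/(2r))$ gives $E_{p'}|B(o,r)|\lesssim r$. Hence $P_{p'}(|K|\ge n)\lesssim1/r+r/n$, and optimising over $r$ gives
$$P_{p'}(|K|\ge n)\lesssim n^{-1/2}+\varepsilon,\qquad \theta(p')\lesssim\varepsilon,\qquad E_{p'}\min(|K|,m)\lesssim\varepsilon^{-1}.\tag{2.2}$$

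**Sprinkling.** Conversely, $p''$-percolation is the union of $p'$-percolation and independent *sprinkled* edges of density $(p''-p')/(1-p')$. Apply BK at the first edge of a path that is not $p'$-open. On any subgraph, for $p'\le p_c$, this gives
$$\tau_{p''}(x,y)\le\tau_{p'}(x,y)+C(p''-p')\sum_{u\sim v}\tau_{p'}(x,u)\tau_{p''}(v,y).\tag{2.3}$$

**Lemma 2.1.** *Let $I$ be a set of edges. Let $P^{(a)}$ have parameter $a$ on $I$ and fixed parameters elsewhere. Let $\mathcal F$ be a family of finite clusters, each touching at most $n$ edges of $I$. For $a$ and $a\pm\eta$ near $p_c$,*
$$P^{(a)}(K\in\mathcal F)^2\le e^{C\eta^2n}\,P^{(a-\eta)}(K\in\mathcal F)\,P^{(a+\eta)}(K\in\mathcal F).$$

*Proof.* We have $a^2\le e^{C\eta^2}(a-\eta)(a+\eta)$, and likewise for $1-a$. This proves the inequality for a single cluster, viewed as a subgraph. Sum using Cauchy–Schwarz. ∎

**Lemma 2.2.** *A finite tree with degrees at most $\Delta$, vertex weights in $[0,F]$ and total weight at least $F$ can be partitioned into subtrees with weights in $[F,(\Delta+2)F]$.*

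*Proof.* Root the tree. Repeatedly remove a minimal descendant subtree of weight at least $F$. Each has weight at most $(\Delta+1)F$. Attach the remainder, of weight less than $F$, to the last piece removed. ∎

## 3. Two inequalities for the boundary of a finite cluster

For a finite set $A$ and $x\in A$, put
$$\mu_A(x)=\sum_{y\sim x,\ y\notin A}P_p(y\leftrightarrow\infty\text{ off }A).$$
By (2.2), $\mu_A(x)\le C_*\varepsilon$ for a constant $C_*$.

**Lemma 3.1 (escape).** *For every finite $A$ and every $a\in A$,*
$$\sum_{x\in A}\tau(a,x)\mu_A(x)\ge\varepsilon/2.$$

*Proof.* Write $\tau^W_s(x,y)$ for the probability of a connection inside $W$ at parameter $s$. It is zero unless $x,y\in W$. By [DT], every finite $W\ni a$ satisfies
$$\sum_{u\in W,\ v\notin W,\ u\sim v}\tau^W_{p_c}(a,u)\ge1.\tag{3.1}$$

Let $\Lambda$ be a finite set containing $A$ and its neighbours. Let $Z\supset V\setminus\Lambda$ be the set of vertices connected to $V\setminus\Lambda$ off $A$. Put $W=V\setminus Z$ and $W'=W\setminus A$. Let $\partial A$ be the set of pairs $(x,y)$ with $x\in A$, $y\notin A$ and $x\sim y$. Define
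$$g(s)=\sum_{(x,y)\in\partial A}\tau(a,x)P_s(y\in Z).$$

The closed pivotal edges for $\{y\in Z\}$ are exactly the edges $uv$ with $v\in Z$ and $u$ connected to $y$ inside $W'$. Given $Z$, the edges inside $W'$ are independent with parameter $s$. Russo's formula therefore gives
$$(1-s)g'(s)=E_s\sum_{u\in W',\,v\in Z,\,u\sim v}\ \sum_{(x,y)\in\partial A}\tau(a,x)\tau_s^{W'}(y,u).\tag{3.2}$$

Let $s\ge p_c$, and apply (3.1) to the random set $W$. The terms with $u\in A$ have total expectation at most $g(s)$. For $u\in W'$, split a path from $a$ to $u$ at its last visit to $A$. By BK and monotonicity,
$$\tau^W_{p_c}(a,u)\le\sum_{(x,y)\in\partial A}\tau(a,x)\tau_s^{W'}(y,u).$$
By (3.2), these terms have total expectation at most $g'(s)$.

Thus $g+g'\ge1$ on $[p_c,p]$, and so $g(p)\ge1-e^{-\varepsilon}\ge\varepsilon/2$. Let $\Lambda\uparrow V$. ∎

**Lemma 3.2 (repulsion).** *Let $H:V\to[0,1]$ satisfy $H(x)\le C_0H(y)$ whenever $x\sim y$. For $0<a\le1$ and $N>0$,*
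$$P_p\Big(m\le|K|<\infty,\ \sum_{x\in K}H(x)\mu_K(x)\ge a\varepsilon N,\ \sum_{x\in K}H(x)^2\le N\Big)\le C\varepsilon e^{-ca^2\varepsilon^2N},$$
*where $c$ may depend on $C_0$.*

*Proof.* Fix $0<\eta\le\varepsilon$. For $e=xy$ put $w_e=\eta\min(H(x),H(y))$. Let $L_e^\pm$ be the likelihood ratio of the parameter $p\pm w_e$ to the parameter $p$, evaluated at the state of $e$. Then $L_e^+L_e^-\ge e^{-Cw_e^2}$. If $e$ is closed, then $L_e^-\ge e^{w_e/2}$.

Fix a finite $\Lambda$, and let $\mathcal A=\{|K|\ge m,\ K\subset\Lambda\}$. Let $Z$ be the set of vertices connected to $V\setminus\Lambda$. On $\mathcal A$, let $\mathcal E$ be the set of edges touching $K$. Let $\mathcal T\subset\mathcal E$ be the set of edges from $K$ to $Z$, all of which are closed. Set
$$X=\prod_{e\in\mathcal E}L_e^-,\qquad Y=\prod_{e\in\mathcal E\setminus\mathcal T}L_e^+.$$

Summing over the values of $K$ gives $E_p[X;\mathcal A]=P_{p-w}(\mathcal A)\lesssim\varepsilon$.

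For $Y$, condition on $Z$. When $o\notin Z$, the cluster $K$ is that of independent percolation on $V\setminus Z$, and $Y$ is its likelihood ratio in that graph. Hence $E_p[Y;\mathcal A]\le P_{p+\varepsilon}(|K|\ge m)\lesssim\varepsilon$.

By Cauchy–Schwarz,
$$E_p\Big[\exp\Big(\tfrac14\sum_{e\in\mathcal T}w_e-C\sum_{e\in\mathcal E}w_e^2\Big);\mathcal A\Big]\le E_p[\sqrt{XY};\mathcal A]\lesssim\varepsilon.$$
Given $K$, an edge $(x,y)\in\partial K$ lies in $\mathcal T$ with probability at least $P_p(y\leftrightarrow\infty\text{ off }K)$. Apply Jensen's inequality conditionally on $K$, and let $\Lambda\uparrow V$:
$$E_p\Big[\exp\Big(c\eta\sum_KH\mu_K-C\eta^2\sum_KH^2\Big);\ m\le|K|<\infty\Big]\lesssim\varepsilon.$$
Take $\eta$ to be a small constant multiple of $a\varepsilon$, and use Markov's inequality. ∎

## 4. Proof of Theorem 1

To use Lemma 3.1, we need to bound the potential $U(x)=\sum_{a\in K}\tau(x,a)$.

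**Lemma 4.1.** *For small $s>0$, the function $f_s=\tau(o,\cdot)\mathbf 1\{\tau(o,\cdot)>s\}$ satisfies $\|f_s\|_1\lesssim s^{-1/2}$.*

*Proof.* Put $\eta=\sqrt s$ and $p'=p_c-\eta$. By Harris's inequality, $\tau(v,o)\le\tau(u,o)/p_c$ for $u\sim v$. So (2.3) gives $\tau(\cdot,o)\le\tau_{p'}(\cdot,o)+g$, where $g=C\eta T_{p'}T\mathbf 1_o$. Since $T_{p'}$ is positive semidefinite,
$$\|g\|_2^2\lesssim\eta^2\chi(p')\langle T\mathbf 1_o,T_{p'}T\mathbf 1_o\rangle\lesssim\eta\nabla.$$
Pointwise, $f_s\le2\tau_{p'}(\cdot,o)+4g^2/s$. Summing gives $\|f_s\|_1\lesssim1/\eta+\eta/s$. ∎

**Lemma 4.2.** *Let $f$ be finitely supported with $0\le f\le\tau(o,\cdot)$, and put $F=1+\varepsilon\|f\|_1$. For $t\ge1$,*
$$P_p(|K|\ge m,\ f(K)\ge tF)\lesssim\varepsilon e^{-c\sqrt t}.$$

*Proof.* **Step 1: the heaviest cluster.** We use the universal tightness argument of [Hu1]. Let $f^*=\max_xf(K_x)$. Suppose that, at some parameter, $P(f^*\ge F')\le1/e$ with $F'\ge1$. Lemma 2.2 and BK give, for integers $j\ge1$,
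$$P(f^*\ge j(\Delta+2)F')\le e^{-j},\qquad P(f(K_z)\ge j(\Delta+2)F')\le e^{1-j}P(f(K_z)\ge F').$$

At $p_c$ we have $E(f^*)^2\le\langle f,Tf\rangle\le\nabla$, so $F'$ can be a constant. Since $E_{p_c}f(K_z)=Tf(z)$, we obtain $E_{p_c}f(K_z)^r\le C^rr!\,Tf(z)$ for $r\ge1$. Also $T^2f\le\nabla$. Hence
$$\sup_x\sum_z\tau(x,z)E_{p_c}f(K_z)^r\le C^rr!.\tag{4.1}$$

At $p$, in a cluster of intrinsic diameter greater than $2\ell$, every vertex has an $\ell$-arm. So
$$f^*\le\sum_af(a)\mathbf 1\{a\text{ has an $\ell$-arm}\}+\Big(\sum_{a,b}f(a)f(b)\mathbf 1\{d_\omega(a,b)\le2\ell\}\Big)^{1/2}.$$
By thinning, $E_pf^*\lesssim F$. Therefore
$$P_p(f^*\ge tF)\lesssim e^{-ct}.\tag{4.2}$$

**Step 2: the ball $B=B(o,2\ell)$.** Let $\mathcal G$ contain each vertex independently with probability $1/m$. By (2.2), $P_p(z\leftrightarrow\mathcal G)\lesssim\varepsilon$.

Suppose that $a_1,\dots,a_r\in B$ and $o\leftrightarrow\mathcal G$. In a breadth-first search tree from $o$, take the subtree spanned by $o,a_1,\dots,a_r$. Some vertex $z$ of this subtree is connected to $\mathcal G$ without using its edges.

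Group the $a_i$ according to where their branches leave the tree path from $o$ to $z$. This gives an ordered partition $(I_1,\dots,I_j)$ of $\{1,\dots,r\}$, and successive branch points $z_1,\dots,z_j=z$. With $z_0=o$, the following events all occur disjointly:
$$\{d_\omega(z_{i-1},z_i)\le2\ell\},\qquad\{d_\omega(z_i,a_l)\le2\ell\text{ for all }l\in I_i\}\qquad(1\le i\le j),\qquad\{z_j\leftrightarrow\mathcal G\}.$$

Apply BK, and thin every factor except the last to $p_c$, at total cost $C^r$. Sum over the $a_l$ with weights $f(a_l)$. Then sum over $z_j,\dots,z_1$ using (4.1):
$$E_p[f(B)^r;o\leftrightarrow\mathcal G]\le\varepsilon C^r\sum_{(I_1,\dots,I_j)}\prod_i|I_i|!=\varepsilon C^r2^{r-1}r!.$$
A cluster of size at least $m$ meets $\mathcal G$ with probability at least $1-1/e$. Thus
$$P_p(|K|\ge m,\ f(B)\ge t)\lesssim\varepsilon e^{-ct}.$$

**Step 3: the rest of the cluster.** Reveal the edges touching $B(o,\ell-1)$. They determine whether $o$ has an $\ell$-arm. This event has probability $O(\varepsilon)$, and it is necessary for $K\ne B$.

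Condition on the revealed edges, and consider percolation on the graph of unrevealed edges. Let $\mathcal L$ be the set of vertices with an $\ell$-arm in that graph. Following a geodesic towards $o$ shows that $K\setminus B\subset\mathcal L$.

Any $j$ given vertices lie in $\mathcal L$ and in distinct clusters with probability at most $(C\varepsilon)^j$. To see this, explore their $\ell$-balls in turn, delete each ball after exploring it, and use (I3) at $p$. Expanding a product over clusters $\mathcal C$ therefore gives, for $y>0$,
$$E\prod_{\mathcal C}\big(1+f(\mathcal C\cap\mathcal L)/y\big)\le\exp(C\varepsilon\|f\|_1/y).$$
If every cluster has weight at most $y$, the product is at least $2^{f(\mathcal L)/y}$.

Take $y=\sqrt t\,F$, and use (4.2), which passes to subgraphs by monotonicity. The conditional probability that $f(\mathcal L)\ge tF$ is then $O(e^{-c\sqrt t})$. Together with Step 2, this proves the lemma. ∎

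*Proof of Theorem 1.* For $n\le m$ the upper bound is (2.2). Let $n\ge m$, and put
$$\lambda=\varepsilon^2n,\qquad s=(\varepsilon/n)^{2/3},\qquad L=\lambda^{7/15},\qquad\mathcal W=\{n\le|K|\le2n\}.$$
On $\mathcal W$ we have $U(o)\le2ns+f_s(K)$. Moreover $ns=\varepsilon s^{-1/2}=\lambda^{1/3}$. Lemmas 4.1 and 4.2 give
$$P_p(\mathcal W,\ U(o)\ge t\lambda^{1/3})\lesssim\varepsilon e^{-c\sqrt t}.$$
Since $L=\lambda^{2/15}\lambda^{1/3}$, integrating this tail yields
$$E_p[U(o);\ U(o)>L,\ \mathcal W]\lesssim\varepsilon e^{-c\lambda^{1/15}}.\tag{4.3}$$

Call $K$ *regular* if $\sum_{x\in K}U(x)\mathbf 1\{U(x)>L\}\le|K|/(4C_*)$. By the mass-transport principle, $o$ can be replaced in (4.3) by a uniformly chosen vertex of $K$. Markov's inequality then gives
$$P_p(\mathcal W,\ K\text{ not regular})\lesssim\varepsilon e^{-c\lambda^{1/15}}.$$

If $K$ is regular, summing Lemma 3.1 over $a\in K$ gives
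$$\frac{\varepsilon|K|}2\le\sum_{x\in K}U(x)\mu_K(x)\le L\,\mu_K(K)+\frac{\varepsilon|K|}4.$$
So $\mu_K(K)\ge\varepsilon n/(4L)$ on $\mathcal W$. Lemma 3.2, with $H=1$ and $N=2n$, gives
$$P_p(\mathcal W,\ K\text{ regular})\lesssim\varepsilon e^{-c\lambda/L^2}=\varepsilon e^{-c\lambda^{1/15}}.$$
Sum over dyadic windows and use $\varepsilon=n^{-1/2}\lambda^{1/2}$. This proves the upper bound.

For the lower bound, let $\mathcal F=\{n\le|K|\le Cn\}$, with $C$ chosen so that $P_{p_c}(\mathcal F)\gtrsim n^{-1/2}$. Lemma 2.1 gives $P_{p_c}(\mathcal F)^2\le e^{C\varepsilon^2n}P_q(\mathcal F)P_p(\mathcal F)$, and $P_q(\mathcal F)\lesssim n^{-1/2}$. The moment estimates follow by summing the tails. ∎

## 5. A local estimate on $\mathbb Z^d$

From now on assume (T). We use the following subcritical bounds, which also hold at $p_c$ with $\xi=\infty$.

**(I4)** [HMS; see also CHS]
$$\tau_q(0,x)\lesssim\langle x\rangle^{2-d}e^{-c|x|/\xi},\qquad r^{-2}e^{-Cr/\xi}\lesssim P_q(\operatorname{rad}K\ge r)\lesssim r^{-2}e^{-cr/\xi}.$$

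Let $G(x,y)\asymp\tau(x,y)$ be the Green function of simple random walk, and write $G(x,A)=\sum_{a\in A}G(x,a)$. Let $H_S(x)$ be the probability that the walk from $x$ hits $S$. We use these standard facts [LL].

- For finite $A$ we have $H_A=Ge_A$, where the equilibrium measure $e_A$ is supported on $A$ and has mass $\operatorname{Cap}(A)$.
- For nonempty $A'\subset A$, $\ \operatorname{Cap}(A)\ge|A'|^2/\sum_{a,b\in A'}G(a,b)$.
- If $S$ is a cube of side $R$, then $H_S(x)\asymp(1+\operatorname{dist}(x,S)/R)^{2-d}$.

The function $H_S$ is superharmonic, so it satisfies the hypothesis of Lemma 3.2 with $C_0$ independent of $S$. If $S$ is a union of cubes of side at least $\xi$, then for each $c>0$,
$$e^{-c\operatorname{dist}(x,S)/\xi}\lesssim_cH_S(x)^2.\tag{5.1}$$

Put $Q_S=\sum_{x\in K}H_S(x)^2$. Call a set $A$ *$L$-sparse* if
$$\sup_x\sum_{a\in A}(|x-a|+\xi)^{2-d}\le L.$$

**The exploration.** Realise $p$-percolation as $q$-percolation together with sprinkled edges of density $O(\varepsilon)$. Let $\mathcal C_0$ be the $q$-cluster of $0$. Write $A_j=\mathcal C_0\cup\dots\cup\mathcal C_j$ and $A_{-1}=\varnothing$.

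At step $j\ge1$, take the first pair $(x_j,y_j)\in\partial A_{j-1}$, in a fixed order, whose sprinkling has not been examined. If this edge is sprinkled, let $\mathcal C_j$ be the $q$-cluster of $y_j$. Otherwise let $\mathcal C_j=\varnothing$.

Given the past, $\mathcal C_j$ is nonempty with probability $O(\varepsilon)$. When nonempty, it is stochastically dominated by $K_{y_j}$ under $P_q$. If $K$ is finite, the procedure stops with $A_j=K$. Each vertex serves as $x_j$ at most $\Delta$ times.

**Proposition 5.1.** *For each $J\ge1$ there is $c_J>0$ such that the following holds for all small $\varepsilon$. Let $S$ be a union of cubes of side at least $\xi$, possibly all of $\mathbb Z^d$. For $L\ge1$ and $n\ge m$,*
$$P_p\big(|K|<\infty,\ |K\cap S|\ge n,\ Q_S\le Jn,\ K\cap S\text{ is $L$-sparse}\big)\le C\varepsilon\exp(-c_J\varepsilon^2n/L^2).$$

*Proof.* Let $\kappa$ be a large constant depending on $J$. Put
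$$D_j=\{x:G(x,A_{j-1}\cap S)>\kappa L\}.$$
Call $b\in\mathcal C_j\cap S$ *bad* if $G(b,\mathcal C_j)>\kappa$ or $b\in D_j$. If $A_{j-1}\cap S$ is $L$-sparse, let $X_j$ be the number of bad points of $\mathcal C_j$. Otherwise let $X_j=0$. Given the past, $X_j$ is an increasing function of the set $\mathcal C_j$.

**Step 1: one piece.** Fix the past, with $A_{j-1}\cap S$ being $L$-sparse. Let $X$ be the number of bad points when $\mathcal C_j$ is replaced by an unconditioned $q$-cluster $K_y$, where $y=y_j$.

By (I2), the expected number of $b\in K_y$ with $G(b,K_y)>\kappa$ is at most $C\chi(q)\nabla/\kappa$.

By sparseness, the average of $G(\cdot,A_{j-1}\cap S)$ over any cube of side $\lceil\xi\rceil$ is $O(L)$. So each such cube contains $O(\xi^d/\kappa)$ points of $D_j$. Split at distance $r=\kappa^{-1/d}\xi$ from $y$ and use (I4):
$$\sum_{x\in D_j}\tau_q(y,x)\lesssim r^2+r^{2-d}\xi^d/\kappa\lesssim\kappa^{-2/d}\varepsilon^{-1}.$$
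Thus $E_qX\lesssim\kappa^{-2/d}/\varepsilon$.

Let $t=c_0/m$, with $c_0$ a small constant. By Hölder's inequality, (2.1), (I4) and (5.1),
$$E_q[e^{tX}-1]\le t\,(E_qX)^{1/3}\,(E_q|K_y\cap S|)^{1/3}\,\big(E_q[|K_y|e^{3t|K_y|}]\big)^{1/3}\lesssim\frac t\varepsilon\,\kappa^{-2/(3d)}H_S(x_j)^2.$$
The sprinkling probability cancels the factor $1/\varepsilon$. For $\kappa$ large we obtain
$$E[e^{tX_j}\mid\text{past}]\le\exp\Big(\frac{t\,H_S(x_j)^2}{4\Delta J}\Big).$$

**Step 2: few points are bad.** The process
$$\mathcal Z_j=\exp\Big(t\sum_{i=0}^jX_i-\frac t{4\Delta J}\sum_{i=1}^jH_S(x_i)^2\Big),$$
frozen when the exploration ends, is a supermartingale. Let $\rho$ be the first $j$ with $|A_j|\ge m$. Then $\mathcal Z_\rho\le e^{tm+t|\mathcal C_\rho|}$.

By (2.1), $E_q[e^{t|K|};|K|\ge m]\lesssim\varepsilon$. At most $\Delta\min(|K|,m)$ steps with $1\le j\le\rho$ are performed. Separating the cases $|\mathcal C_\rho|<m$ and $|\mathcal C_\rho|\ge m$, and using (2.2), gives
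$$E[\mathcal Z_\rho;\rho<\infty]\lesssim P_p(|K|\ge m)+\varepsilon+\varepsilon^2E_p\min(|K|,m)\lesssim\varepsilon.$$

Suppose that the event of the proposition occurs with more than $n/2$ bad points. Then $\rho<\infty$, and the final value of $\mathcal Z$ is at least $e^{tn/4}$. By the maximal inequality applied from time $\rho$, this has probability $O(\varepsilon e^{-tn/4})$.

**Step 3: capacity.** Otherwise, the set $A'$ of points of $K\cap S$ that are not bad satisfies $|A'|\ge n/2$. Charge each pair of points in different pieces to the later piece. This gives $\sum_{a,b\in A'}G(a,b)\le3\kappa L|A'|$, and so $\operatorname{Cap}(K\cap S)\ge n/(6\kappa L)$.

Integrate Lemma 3.1, with $A=K$, against $e_{K\cap S}$. Since $Te_{K\cap S}\lesssim H_{K\cap S}\le H_S$, we get
$$\sum_{x\in K}H_S(x)\mu_K(x)\gtrsim\frac{\varepsilon n}{\kappa L}.$$
Lemma 3.2, with $N=Jn$, completes the proof. ∎

We also need to exclude local densities much larger than $\varepsilon$.

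**Lemma 5.2.** *There is $C_1\ge1$ such that $P_p(|K\cap S|\ge n)\le e^{-c\varepsilon^2n}$ for every finite $S$ and all $n\ge\max(m,C_1\varepsilon|S|)$.*

*Proof.* On this event, Lemma 2.2 gives $j=\lceil n/((\Delta+2)m)\rceil$ disjoint open trees, each containing at least $m$ points of $S$. So there are at least $j!\,m^j$ tuples $(x_1,\dots,x_j)\in S^j$ for which the events $\{|K_{x_i}|\ge m\}$ occur disjointly.

By BK and (2.2), the expected number of such tuples is at most $(C\varepsilon|S|)^j$. The probability is therefore at most $(C\varepsilon^3|S|)^j/j!\le\exp(-j+eC\varepsilon^3|S|)$. ∎

*Proof of Theorem 2(a).* Only the upper bound for $n\ge m$ remains. Put $v=\xi^{d-2}$, so that $\varepsilon^2v=\xi^{d-6}$. We apply Proposition 5.1 to windows $n\le|K|\le2n$, with $S=\mathbb Z^d$ and $J=2$.

If $m\le n\le v$, then $K$ is $2$-sparse. The window has probability $O(\varepsilon e^{-c\varepsilon^2n})$.

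Next let $v\le n\le\xi^{15d}$. By Lemma 5.2, outside an event of probability $(Cn)^de^{-c\varepsilon^2v}$, a cluster in the window has at most $Cv$ points in each cube of side $\lceil\xi\rceil$. Splitting the defining sum at distance $\xi(n/v)^{1/d}$ shows that $K$ is then $L$-sparse with $L=C(n/v)^{2/d}$. For this $L$ we have $\varepsilon^2n/L^2\gtrsim\varepsilon^2v$.

For sizes above $\xi^{15d}$, use Theorem 1. Altogether,
$$P_p(v\le|K|<\infty)\lesssim\xi^Ce^{-c\xi^{d-6}}\lesssim v^{-1/2}e^{-c'\varepsilon^2v}.$$
Summing the dyadic windows below $v$ completes the proof. ∎

## 6. The correlation length

We first extract from any long path a one-dimensional subset of low entropy. A coarse-graining with a similar purpose appears in [GRS].

**Lemma 6.1.** *Consider a finite path in $\mathbb Z^d$, with steps of sup norm at most $1$, from $0$ to a point of norm at least $N$. It contains distinct points $z_1=0,z_2,\dots,z_N$ such that*

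*(i) $\sum_i|z_{i+1}-z_i|^{1/2}\le4N$;*

*(ii) every ball of radius $r\ge1$ contains at most $Cr$ of these points.*

*Proof.* Choose the points successively, starting with $z_1=0$. Call a dyadic cube of side $2^k$, $k\ge0$, *full* when it contains $2^k$ chosen points. After choosing $z_i$, let $\mathcal Q_i$ be the largest full cube containing it. If the path ends in $\mathcal Q_i$, stop. Otherwise let $z_{i+1}$ be the point following the last visit to $\mathcal Q_i$.

By induction, the path from $z_{i+1}$ onwards avoids all cubes that are already full. Hence the points are distinct, and the cubes $\mathcal Q_i$ are distinct. Also, no dyadic cube contains more chosen points than its side length, which gives (ii).

When the procedure stops, the maximal cubes among the $\mathcal Q_i$ are disjoint. Their union is connected for sup-norm adjacency and contains both ends of the path. So their side lengths sum to more than $N$. This sum equals the number of chosen points.

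Keep the first $N$ points. At most $N2^{-k}$ of the cubes $\mathcal Q_1,\dots,\mathcal Q_{N-1}$ have side $2^k$. Since $|z_{i+1}-z_i|$ is at most the side of $\mathcal Q_i$, and $\sum_k2^{-k/2}<4$, property (i) follows. ∎

*Proof of Theorem 2(b).*

**Step 1: coarse-graining.** Let $L_0$ be a large constant, and put $R=\lceil L_0\xi\rceil$. Until $L_0$ is fixed, constants do not depend on it unless indicated. Tile $\mathbb Z^d$ by the *blocks* $Rz+[0,R)^d$.

Suppose that $r\le\operatorname{rad}K<2r$, where $r\ge3R$. Put $N=\lfloor r/R\rfloor-1$. Lemma 6.1 gives a set $\Gamma$ of $N$ block indices such that $K$ meets all the corresponding blocks. Let $S$ be the union of these blocks, and put
$$n_*=\max_{u\in\mathbb Z^d}|K\cap(S+Ru)|.$$
The maximum is attained at some $u$ with $|u|\le CN$.

For $x$ in the block with index $z$, Cauchy–Schwarz and (ii) give
$$H_S(x)^2\lesssim\Big(\sum_{\gamma\in\Gamma}\langle z-\gamma\rangle^{-2}\Big)\sum_{\gamma\in\Gamma}\langle z-\gamma\rangle^{6-2d}\lesssim\sum_{\gamma\in\Gamma}\langle z-\gamma\rangle^{6-2d}.$$
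Since $d>6$, the function $\langle u\rangle^{6-2d}$ is summable. Hence there is a constant $J_0\ge1$ such that
$$Q_{S'}\le J_0n_*\quad\text{for every subset $S'$ of any translate }S+Ru.\tag{6.1}$$

We next count the possible subsets of the sets $\Gamma+u$. By (i), each is the range of a sequence whose total length from $0$, in the metric $|\cdot|^{1/2}$, is at most $CN$. For $0<\eta\le1$, the number of such sequences with $k$ terms is at most $e^{C\eta N}\big(\sum_ze^{-\eta|z|^{1/2}}\big)^k$. So the number of possible subsets with at most $k$ elements is at most
$$\exp(C\eta N+C_\eta k).\tag{6.2}$$
In particular, there are at most $e^{CN}$ possible subsets in all.

**Step 2: the case $n_*\le aL_0Nm$.** Here $a$ is a small constant. Fix $\Gamma$. Let $\mathcal F$ be the family of finite clusters that meet all $N$ blocks and satisfy $Q_S\le J_0aL_0Nm$.

Let $I$ be the set of edges with an endpoint within distance $R$ of $S$. We have $H_S\ge c$ on the endpoints of these edges, so $K$ touches at most $CQ_S$ of them. Let $P'$ have parameter $q$ on $I$ and $p$ elsewhere. By Lemma 2.1,
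$$P_p(\mathcal F)^2\le e^{CaL_0N}P'(\mathcal F).$$

Under $P'$, run the exploration of Section 5 with no sprinkling on $I$. Let $Y_j$ be the number of blocks of $S$ met by $\mathcal C_j$. Let $r_j$ be the radius of $\mathcal C_j$ about its starting point. By (ii), $Y_j\le C(1+r_j/R)$.

For $j\ge1$, a nonempty piece has $\operatorname{dist}(y_j,S)>R$. Hence
$$Y_j\le C(r_j/R)\,\mathbf 1\{r_j\ge\operatorname{dist}(y_j,S)\}.$$
By (I4) and (5.1), for a small constant $c_1$,
$$E'[e^{c_1L_0Y_j}-1\mid\text{past}]\lesssim\varepsilon\,\xi^{-2}e^{-c\operatorname{dist}(y_j,S)/\xi}\lesssim\varepsilon^2H_S(x_j)^2.$$
Also $E'e^{c_1L_0Y_0}\le C(L_0)$.

On $\mathcal F$ we have $\sum_jY_j\ge N$. The associated exponential supermartingale gives
$$P'(\mathcal F)\le C(L_0)\exp(-c_1L_0N+CaL_0N).$$
Fix $a$ so small that $P_p(\mathcal F)\le C(L_0)e^{-c_1L_0N/4}$. For $L_0$ large, the sum over the $e^{CN}$ choices of $\Gamma$ is at most $C(L_0)e^{-N}$.

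**Step 3: the case $n\le n_*<2n$, where $n=2^iaL_0Nm$ and $i\ge0$.** Take $L_0\ge3/a$. Then $n/3\ge m$ and $N\le\varepsilon^2n/(aL_0)$.

Recall that $v=\xi^{d-2}$. Classify the blocks of a maximising translate of $S$ by the number of points of $K$ they contain. A block is *light* if this number is at most $v$, *overfull* if it exceeds $6C_1\varepsilon R^d$, and *heavy* otherwise.

The union $S'$ of one of the three classes satisfies $n/3\le|K\cap S'|<2n$. By (6.1), $Q_{S'}\le2J_0n$. For each deterministic candidate $S'$, the probability of this is bounded as follows.

- *Light blocks.* By (ii), $K\cap S'$ is $C$-sparse. Proposition 5.1, with $J=6J_0$, gives $Ce^{-c\varepsilon^2n}$, where $c$ is independent of $L_0$.
- *Heavy blocks.* Now $K\cap S'$ is $CL_0^d$-sparse. Proposition 5.1 gives $Ce^{-c(L_0)\varepsilon^2n}$.
- *Overfull blocks.* Here $n/3\ge C_1\varepsilon|S'|$. Lemma 5.2 gives $e^{-c\varepsilon^2n}$.

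In the light case there are at most $e^{CN}\le\exp(C\varepsilon^2n/(aL_0))$ candidates. Fix $L_0$ large enough to absorb this factor and to complete Step 2.

In the other two cases, $S'$ has at most $2n/v=2\xi^{6-d}\varepsilon^2n$ blocks. By (6.2), there are at most $\exp\big((C\eta+2C_\eta\xi^{6-d})\varepsilon^2n\big)$ candidates. This factor is absorbed by taking first $\eta$ small and then $\varepsilon$ small.

The case therefore has probability $O(e^{-c\varepsilon^2n})$. Sum over $i$, add Step 2, and sum over dyadic values of $r$. We obtain
$$P_p(r\le\operatorname{rad}K<\infty)\le Ce^{-cr/\xi}.\tag{6.3}$$
This bound is trivial for $r<3R$.

**Step 4: the prefactor.** For $r\ge C\xi\log\xi$, (6.3) implies the stated upper bound with a smaller $c$.

For $p'\le p_c+3\varepsilon$, split according to whether $0$ has an $\ell$-arm. Thinning gives $P_{p'}(\operatorname{rad}K\ge r)\lesssim\varepsilon+r^{-2}$. This covers $r\le\xi$.

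For $\xi\le r\le C\xi\log\xi$, put $n=b\xi^3r$, where $b$ is a small constant. Then $n\le v$, so part (a) gives $P_p(n\le|K|<\infty)\lesssim_b\varepsilon e^{-cbr/\xi}$. Lemma 2.1, with parameters $q$, $p$ and $p+2\varepsilon$, gives
$$P_p(\operatorname{rad}K\ge r,\ |K|\le n)^2\lesssim e^{Cbr/\xi}\cdot\varepsilon e^{-cr/\xi}\cdot\varepsilon.$$
For $b$ small, these two estimates give the upper bound in this range.

**Step 5: the lower bound.** Let $n=C'\min(r^4,\xi^3r)$ and $\mathcal F=\{\operatorname{rad}K\ge r,\ |K|\le n\}$. For $C'$ large, (I4) and (2.1) give $P_q(\mathcal F)\gtrsim r^{-2}e^{-Cr/\xi}$. Lemma 2.1 gives
$$P_q(\mathcal F)^2\le e^{Cr/\xi}P_{q-2\varepsilon}(\mathcal F)P_p(\mathcal F).$$
Since $P_{q-2\varepsilon}(\mathcal F)\lesssim r^{-2}$, the lower bound follows. ∎

*Proof of Theorem 2(c).* We use the conditioning device of [HS, Lemma 4.3]. Condition on the set $Z$ of vertices connected to the complement of a large box. Apply (2.3) in the graph $\mathbb Z^d\setminus Z$, and bound the $q$-connections by their values in $\mathbb Z^d$. Averaging over $Z$ and letting the box grow gives
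$$\tau_p^f\le\tau_q+\Pi*\tau_p^f,\qquad\Pi(x)=C\varepsilon\langle x\rangle^{2-d}e^{-c|x|/\xi}.$$

Standard convolution estimates, with a smaller $c$, give
$$\sum_{j<d}(\Pi^{*j}*\tau_q)(x)\lesssim\langle x\rangle^{2-d}e^{-c|x|/\xi},\qquad\Pi^{*d}(x)\lesssim\xi^{-d}e^{-c|x|/\xi}.$$

For small $c'$, Theorem 1, part (b) and Cauchy–Schwarz give
$$\sum_x\tau^f_p(0,x)e^{c'|x|/\xi}\lesssim\chi^f(p)+E_p[|K|^2;|K|<\infty]^{1/2}\,E_p[e^{2c'\operatorname{rad}K/\xi};\ \xi\le\operatorname{rad}K<\infty]^{1/2}\lesssim\xi^2.$$
Hence $(\Pi^{*d}*\tau^f_p)(x)\lesssim\xi^{2-d}e^{-c'|x|/\xi}$. Iterating the first inequality $d$ times proves (c). ∎

## 7. The scaling function

Aizenman and Barsky [AB] proved an inequality of the form $\partial_pM\le CM\partial_hM$. We show that below $p_c$ the scaling limit satisfies the corresponding equality, and we continue it analytically through $p_c$. Theorem 1 then allows us to remove the field. In this section $p$ is a free parameter, and $\Lambda_n=[-n,n]^d$.

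We need one more known result, the construction of the incipient infinite cluster.

**(I5)** [CCHS1, Theorem 1.1] Under (T) there is a probability measure $\nu$ such that, for each cylinder event $E$,
$$P_{p_c}(E\mid0\leftrightarrow Y\text{ off }Z)\to\nu(E)\quad\text{as }\operatorname{dist}(0,Y\cup Z)\to\infty.$$
Here $Y$ and $Z$ range over all vertex sets for which the conditioning event is possible.

For a field $h:\mathbb Z^d\to[0,\infty)$, let $\mathcal G$ contain each $x$ independently with probability $1-e^{-h(x)}$. Put
$$u(x)=E_p[1-e^{-h(K_x)}],\qquad F_{zy}=E_p\big[(1-e^{-h(K_z)})(1-e^{-h(K_y)});\ K_z\ne K_y\big].$$

The next lemma is related in spirit to the several-cluster limits at $p_c$ in [BH].

**Lemma 7.1.** *For each $y\sim0$ there is $\beta_y\in[0,1]$ such that*
$$F_{0y}=\beta_yu(0)u(y)+o(\delta^2)$$
*as $\delta\downarrow0$ and $p\uparrow p_c$. For each fixed $C$, this is uniform over fields $0\le h\le C\delta^2$.*

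*Proof.* By (I1), $u\lesssim\delta$. We first claim that, for each cylinder event $E$,
$$P_p(E,\ 0\leftrightarrow\mathcal G)=\nu(E)u(0)+o(\delta).\tag{7.1}$$

Fix a large $n$. Let $Z$ be the set of vertices connected to $\mathcal G$ off $\Lambda_n$. Let $Y$ be the set of vertices of $\Lambda_n$ with an open edge to $Z$. The set $\mathcal G$ meets $\Lambda_n$ with probability $O_n(\delta^2)$. If it does not, then $\{0\leftrightarrow\mathcal G\}=\{0\leftrightarrow Y\text{ off }Z\}$.

Given $(Y,Z)$, the edges not touching $Z$ are independent with parameter $p$. If $Y\ne\varnothing$, the last event has conditional probability at least $c(n)>0$. It is determined by the edges in $\Lambda_R$, up to an error at most $P_{p_c}(0\leftrightarrow\Lambda_R^c)$. So replacing $p$ by $p_c$ changes $P_p(E\mid0\leftrightarrow Y\text{ off }Z)$ by $o(1)$, uniformly in $(Y,Z)$. Apply (I5) and let $n\to\infty$ to obtain (7.1).

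Now let $(\omega',\mathcal G')$ be an independent copy of $(\omega,\mathcal G)$, and let $K$ be the cluster of $0$ in $\omega$. Conditioning on $K$ gives
$$F_{0y}=P(0\leftrightarrow\mathcal G\text{ in }\omega,\ y\leftrightarrow\mathcal G'\text{ off }K\text{ in }\omega')\le u(0)u(y).\tag{7.2}$$
For $r<R$, let $A$ be the set of points of $\Lambda_r$ joined to $0$ by an $\omega$-open path inside $\Lambda_R$. Let $\mathcal E$ be the cylinder event $\{y\leftrightarrow\Lambda_R^c\text{ off }A\text{ in }\omega'\}$. We make three replacements in (7.2).

*First, replace $K$ by $K\cap\Lambda_r$.* This matters only if a self-avoiding open path from $y$ to $\mathcal G'$ visits $K\setminus\Lambda_r$. By BK, the error is at most
$$C\delta^2\sum_{z\notin\Lambda_r}T^2(0,z)T(z,y).$$
By the triangle condition, the sum tends to $0$ as $r\to\infty$.

*Second, replace $K\cap\Lambda_r$ by $A$.* This matters only if a self-avoiding open path from $0$ to some $z\in\Lambda_r$ leaves $\Lambda_R$. Some vertex $w$ of that path is disjointly connected to $\mathcal G$. The error is at most
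$$C\delta^2\sum_{z\in\Lambda_r}\sum_w\min\{\tau(0,w)\tau(w,z),\ P_{p_c}(0\leftrightarrow\Lambda_R^c)\}.$$
For fixed $r$, the sum tends to $0$ as $R\to\infty$, by dominated convergence.

*Third, replace $\{y\leftrightarrow\mathcal G'\text{ off }A\}$ by $\mathcal E\cap\{y\leftrightarrow\mathcal G'\}$.* If only the former occurs, then $\mathcal G'$ meets $\Lambda_R$. If only the latter occurs, consider a path from $y$ to $\mathcal G'$ after its last visit to $A$. It shows that $\{y\leftrightarrow\Lambda_R^c\}$ and $\{\Lambda_r\leftrightarrow\mathcal G'\}$ occur disjointly. The error is at most
$$O_R(\delta^3)+C\delta^2|\Lambda_r|\,P_{p_c}(y\leftrightarrow\Lambda_R^c).$$

Apply (7.1) in both copies. The resulting probability is $(\nu\otimes\nu_y)(\mathcal E)\,u(0)u(y)+o(\delta^2)$, where $\nu_y$ is the translate of $\nu$ to $y$. Let $r,R\to\infty$ along a sequence for which the coefficients of $\delta^2$ in the errors vanish and $(\nu\otimes\nu_y)(\mathcal E)$ converges. Call the limit $\beta_y$. ∎

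*Proof of Theorem 3.* Fix $k$, and define
$$\phi_\delta(t,s)=\delta^{-1}M(p_c+t\delta,s\delta^2),\qquad\psi_\delta(t,s)=\delta\,\hat\tau_{p_c+t\delta,\,s\delta^2}(\sqrt\delta\,k).$$

**Step 1: analytic subsequential limits.** For real $p_0$ near $p_c$ and $p=p_0+i\eta$,
$$|p^a(1-p)^b|\le e^{C\eta^2(a+b)}p_0^a(1-p_0)^b.$$
The event $\{|K|\ge j\}$ is decided by an exploration of at most $\Delta j$ edges. So its probability is a polynomial in $p$, and
$$|P_p(|K|\ge j)|\le e^{C_2\eta^2j}P_{p_0}(|K|\ge j).$$
The same comparison holds for the probability of each individual cluster of size $j$.

Apply these comparisons to the series
$$M(p,h)=(1-e^{-h})\sum_{j\ge1}e^{-h(j-1)}P_p(|K|\ge j)$$
and to the sum over clusters defining $\hat\tau_{p,h}$. By (2.2), the functions $\phi_\delta$ and $\psi_\delta$ are holomorphic and uniformly bounded, for small $\delta$, near each compact subset of the convex domain
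$$\Omega=\{(t,s)\in\mathbb C^2:\operatorname{Re}s>C_2(\operatorname{Im}t)^2\}.$$
By Montel's theorem, every sequence $\delta\to0$ has a subsequence along which they converge on $\Omega$, with all derivatives, to holomorphic functions $\phi$ and $\psi$.

**Step 2: the equations.** Let $t<0$ and $s>0$. Then $p<p_c$, so the exponential tail of $|K|$ justifies the following differentiations. For a general field, Russo's formula reads
$$(1-p)\,\partial_pu(x)=\sum_{(z,y):\,z\sim y}P_p(x\leftrightarrow z,\ z\not\leftrightarrow\mathcal G,\ y\leftrightarrow\mathcal G)=\sum_{\text{edges }zy}\frac{\partial F_{zy}}{\partial h(x)}.\tag{7.3}$$

For $\alpha=(\alpha_1,\alpha_2)$ near $0$, take
$$h(x)=\delta^2\big(s+\alpha_1\cos(\sqrt\delta\,k\cdot x)+\alpha_2\sin(\sqrt\delta\,k\cdot x)\big),\qquad\Phi=\frac1{2\delta^2}\sum_{y\sim0}F_{0y}.$$
Write
$$\mathcal D=\partial_{\alpha_1}^2+\partial_{\alpha_2}^2=\delta^4\sum_{x,x'}\cos\big(\sqrt\delta\,k\cdot(x-x')\big)\,\partial_{h(x)}\partial_{h(x')}.$$
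Note that $\partial u(x)/\partial h(x')=E_p[e^{-h(K_x)};x'\in K_x]$. At $\alpha=0$, translation invariance, (7.3) and the derivative of (7.3) in $h(x')$ give
$$(1-p)\,\partial_t\phi_\delta=\partial_s\Phi,\qquad(1-p)\,\partial_t\psi_\delta=\mathcal D\Phi.\tag{7.4}$$

Put $\tilde u=u/\delta$. At $\alpha=0$,
$$\tilde u(x)=\phi_\delta,\qquad\nabla_\alpha\tilde u(x)=\psi_\delta\cdot\big(\cos(\sqrt\delta\,k\cdot x),\,\sin(\sqrt\delta\,k\cdot x)\big),\qquad\mathcal D\tilde u(x)=\partial_s\psi_\delta.$$
The last identity follows by re-rooting the cluster, using translation invariance.

By Lemma 7.1, $\Phi-\frac12\sum_y\beta_y\tilde u(0)\tilde u(y)\to0$ for real $(s,\alpha)$. This difference is holomorphic in $(s,\alpha)$. It is locally uniformly bounded, by (7.2) and the inequality $|1-e^{-z}|\le\min(2,|z|)$ for $\operatorname{Re}z\ge0$. By Vitali's theorem, its derivatives also tend to $0$.

With $\beta=\sum_{y\sim0}\beta_y/(1-p_c)$, passing to the limit in (7.4) gives
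$$\partial_t\phi=\beta\,\phi\,\partial_s\phi,\qquad\partial_t\psi=\beta\,(\psi^2+\phi\,\partial_s\psi).\tag{7.5}$$
We have proved this for real $t<0$ and $s>0$. By the identity theorem, it holds throughout $\Omega$.

**Step 3: solving the equations.** The Hara–Slade formula (1.1) supplies the initial data
$$\phi(0,s)=\mathsf A\sqrt{s/2},\qquad\psi(0,s)=\frac{\mathsf A}{\mathsf D^2k^2+2^{3/2}\sqrt s}.$$
These data and (7.5) determine all $t$-derivatives at $t=0$. Hence there is at most one real-analytic solution on $\mathbb R\times(0,\infty)$.

Direct substitution shows that the two functions in Theorem 3 form such a solution, with $\mathsf B=2^{-3/2}\beta\mathsf A$. All subsequential limits therefore coincide with them. This proves convergence for $s>0$.

Lemma 3.1 with $A=\{0\}$ gives $\theta(p_c+\delta)\ge\delta/(2\Delta)$. So $\phi(1,s)\ge1/(2\Delta)$ for every $s>0$, which forces $\mathsf B>0$.

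**Step 4: removing the field.** Let $t\ne0$. Use Theorem 1 if $t>0$, and (I1) and (I2) if $t<0$. Uniformly in small $\delta$,
$$|\phi_\delta(t,s)-\phi_\delta(t,0)|\le s\delta\,E_p[|K|;|K|<\infty]\lesssim s/|t|,$$
$$|\psi_\delta(t,s)-\psi_\delta(t,0)|\le s\delta^3E_p[|K|^2;|K|<\infty]\lesssim s/|t|^3.$$
Letting $\delta\to0$ and then $s\to0$ proves convergence at $s=0$. The statements about $\theta$, $\chi^f$ and $\chi$ are the cases $t=\pm1$, $s=0$, $k=0$. ∎
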